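\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\term}[1]{{\textit{\textbf{#1}}}}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ran}{ran}

\begin{document}
\baselineskip 18pt

\title[Dissipative operators with compact imaginary part]{Every dissipative operator with compact imaginary part has invariant subspaces}
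\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a bounded operator on an infinite-dimensional complex Hilbert space whose imaginary part is positive and compact has an invariant subspace of infinite dimension and codimension, and is triangularizable. Such a subspace also exists for every contraction $T$ with $I-T^*T$ compact. No rate of decay of the singular values is required. Thus, for dissipative operators, the summability condition in Macaev's theorem of 1961 can be removed altogether.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Much of the work on the Invariant Subspace Problem has been devoted to compact perturbations of well understood operators. Compact operators themselves have non-trivial invariant subspaces, by the theorem of Aronszajn and Smith~\cite{AS}. Liv\v{s}ic~\cite{Li} constructed triangular models for trace class perturbations of self-adjoint operators, and larger ideals were treated by Macaev~\cite{Ma} and Schwartz~\cite{Sc}, among others; see \cite[Chapter~6]{RR}. Very recently Guo, Jiang, Wang and Zhu~\cite{GJWZ} found invariant subspaces for all trace class perturbations of subnormal operators. Since Hilbert space is now known to carry operators without invariant subspaces (see \cite{Cl} and \cite{Ba}), results of this kind cannot be absorbed into a theorem about all operators.

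A subspace of infinite dimension and infinite codimension is called a \term{half-space}~\cite{APTT}. Popov and Tcaciuc~\cite{PT} showed that every operator on an infinite-dimensional reflexive space acquires an invariant half-space after a suitable perturbation of rank at most one, and Tcaciuc~\cite{Tc} extended this to all Banach spaces. In those theorems the perturbation may be chosen. Here we consider the classical problem in which it is given:

\emph{Does every compact perturbation of a self-adjoint operator on a complex Hilbert space have a non-trivial invariant subspace?}

These are exactly the operators $A$ for which $\im A=(A-A^*)/2i$ is compact. Such an $A$ is \term{dissipative} if $\im A\ge0$. Throughout, Hilbert spaces are complex and separable, operators are bounded, subspaces are closed, and $\cH$ is infinite dimensional. The strongest classical result in terms of the size of $\im A$ is the following.

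\begin{theorem}\cite{Ma}\label{macaev}
If the singular values $s_n$ of $\im A$ satisfy $\sum_n s_n/n<\infty$, then $A\in\mathcal B(\cH)$ has a non-trivial invariant subspace.
\end{theorem}

The proofs of this and of related theorems rest on growth estimates for the resolvent, and compactness alone provides no such estimates. For an arbitrary compact imaginary part, Lomonosov~\cite{Lo92} obtained invariant \emph{real}-linear subspaces, and Simoni\v{c}~\cite{Si} solved the problem for real Hilbert spaces. The parallel question for the unit circle concerns contractions $T$ with $I-T^*T$ compact. The theorem of Brown, Chevreau and Pearcy~\cite{BCP} answers it when the spectrum contains the whole circle, but this never happens for the Cayley transform of a bounded operator. As far as we know, the dissipative case of the problem has remained open.

We settle that case. Every contraction $T$ with $I-T^*T$ compact has an invariant half-space (Theorem~\ref{halfspace}). So does every dissipative operator with compact imaginary part, and such an operator is moreover triangularizable (Theorem~\ref{dissipative}). For these operators, then, no perturbation is needed in the theorem of~\cite{PT}. Both results come from a general criterion (Theorem~\ref{maintheorem}): a contraction with spectrum in the unit circle has a non-trivial invariant subspace as soon as one sequence $(\ip{T^nx,y})_{n\in\mathbb Z}$, with $x,y\ne0$, is the moment sequence of a measure on the circle. We do not settle the problem for imaginary parts of indefinite sign.

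The strategy of correcting approximate solutions of equations for $\ip{T^nx,y}$ goes back to S.~Brown~\cite{Br}. The use of Lomonosov's inequality and of extremal arguments for operators with compact imaginary part is due to Lomonosov and Simoni\v{c}. Our argument uses the second variation of a non-convex functional, which is analyzed by means of commutant lifting.

We write $\D$ for the open unit disc, $\T$ for the unit circle, and $m$ for normalized Lebesgue measure on $\T$. The spaces $L^p$ and $H^\infty$, and all integrals in which no measure is indicated, refer to $m$. We shall freely use the following standard facts, see \cite[Chapters I--III]{NF}.

\begin{proposition}\label{facts}
Let $T\in\mathcal B(\cH)$ be a contraction.
\begin{enumerate}
\item $T$ is the orthogonal sum of a unitary operator and a completely non-unitary contraction.
\item There is a unitary operator $V$ on a space $\cG_-\oplus\cH\oplus\cG_+$ such that $V\cG_+\subseteq\cG_+$ and $V^*\cG_-\subseteq\cG_-$, while $Vx-Tx\in\cG_+$ and $V^*x-T^*x\in\cG_-$ for all $x\in\cH$.
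\item If $T$ is completely non-unitary, the polynomial calculus extends to a contractive homomorphism $f\mapsto f(T)$ on $H^\infty$, and each functional $f\mapsto\ip{f(T)x,y}$ has the form $f\mapsto\int fh$ with $h\in L^1$.
\end{enumerate}
\end{proposition}

\section{Contractions with spectrum in the unit circle}\label{main}

For an operator $R$ we put $\re R=(R+R^*)/2$ and denote its spectrum by $\sigma(R)$. Recall that $\re R\le\theta I$ implies $\norm{e^{sR}}\le e^{s\theta}$ for $s\ge0$. Multiplication by the variable $t$, on $L^2$ or on $L^2(E)$ for $E\subseteq\T$, is denoted by $Z$. A \term{conjugation} is an antilinear isometric involution. A subspace is \term{bi-invariant} for an invertible operator if it is invariant under the operator and under its inverse.

Two known theorems will be needed. The first is the Hilbert space case of Stegall's variational principle~\cite{St}. It is usually stated on a closed ball, and the growth condition reduces the version below to that one.

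\begin{theorem}[Stegall]\label{stegall}
Let $\varphi$ be a lower semicontinuous function from a Hilbert space to $(-\infty,\infty]$, not identically infinite, with $\varphi(v)\ge\delta\norm v^2-C$ for some $\delta,C>0$. Then there are vectors $w$ of arbitrarily small norm such that $\varphi+\re\ip{\cdot,w}$ attains its minimum at a point to which every minimizing sequence converges in norm.
\end{theorem}

The second is the operator form of Nehari's theorem (compare~\cite{Pa}).

\begin{theorem}[Sz.-Nagy, Foias]\label{nehari}
Let $U$ be unitary, let $\cS_1$ be invariant under $U$, and let $\cS_2$ be invariant under $U^*$. If $\Gamma:\cS_1\to\cS_2$ satisfies $\Gamma U|_{\cS_1}=P_{\cS_2}U\Gamma$, then $\Gamma=P_{\cS_2}S|_{\cS_1}$ for some operator $S$ commuting with $U$ such that $\norm S=\norm\Gamma$.
\end{theorem}

Indeed, the commutant lifting theorem \cite[Theorem II.2.3]{NF} provides $S$ on $\cS_1$. One extends it by $SU^{-n}v=U^{-n}Sv$ to the reducing subspace generated by $\cS_1$, and by zero on the orthogonal complement of that subspace.

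The next proposition will supply directions of negative second variation. Let $E\subseteq\T$ be a Borel set of positive measure. We call $(\alpha,\beta,\rho)$ an \term{admissible triple} on $E$ if $\alpha,\beta$ are bounded Borel functions on $E$, $\rho>0$ is a number, and
\[
\inf_E\abs\beta>\rho,\qquad \re(\alpha/\beta)\le0\ \text{ on }E.
\]

\begin{proposition}\label{key}
Let $U_0$ be a unitary operator and $J_0$ a conjugation on $\cK_0$, with $J_0U_0J_0=U_0^*$. On $\cK=\cK_0\oplus L^2(E)\oplus L^2(E)$ define
\[
U=U_0\oplus Z\oplus Z,\qquad J(v,c,d)=(J_0v,\bar c,\bar d).
\]
Let $\cL$ be a $U$-invariant subspace with $J\cL=\cL^\perp$, put $\cL_0=\{(v,c,d)\in\cL: d=0\}$, and assume that
\begin{equation}\label{onto}
\cL=\cL_0+(U-\zeta)\cL\qquad\text{for all }\zeta\in\D.
\end{equation}
Then for every admissible triple $(\alpha,\beta,\rho)$ on $E$ there is $(v,c,d)\in\cL$ such that
\[
\Bigl|\int_E(\alpha c^2+\beta d^2)\Bigr|>\rho\bigl(\norm v^2+\norm c^2\bigr).
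\]
\end{proposition}

\begin{proof}
Suppose there is no such vector. Extend $\alpha$ and $\beta$ by zero to $\T$ and put $\theta=\rho/\inf_E\abs\beta<1$. Let $P_c$ and $P_d$ be the projections onto the second and third summands of $\cK$, and let $Q=I-P_d$.

Step 1: an operator leaving $\cL$ invariant. For $\ell=(v,c,d)$ and $\ell'=(v',c',d')$ in $\cL$ put
\[
B(\ell,\ell')=\int_E(\alpha cc'+\beta dd').
\]
This is a symmetric bilinear form with $\abs{B(\ell,\ell)}\le\rho\norm{Q\ell}^2$. Polarization and the parallelogram law give $2\abs{B(\ell,\ell')}\le\rho(\norm{Q\ell}^2+\norm{Q\ell'}^2)$, and rescaling gives $\abs{B(\ell,\ell')}\le\rho\norm{Q\ell}\norm{Q\ell'}$. Let $\cS$ be the closure of $Q\cL$. There is therefore an operator $\Gamma:\cS\to J\cS$ of norm at most $\rho$ with
\[
\ip{\Gamma Q\ell,JQ\ell'}=B(\ell,\ell').
\]
The space $\cS$ is invariant under $U$, the space $J\cS$ is invariant under $U^*$, and the identity $B(U\ell,\ell')=B(\ell,U\ell')$ says that $\Gamma U|_\cS=P_{J\cS}U\Gamma$. Theorem~\ref{nehari}, applied in $\ran Q$, gives $S=QSQ$ commuting with $U$ such that $\norm S\le\rho$ and $\ip{S\ell,J\ell'}=B(\ell,\ell')$ for $\ell,\ell'\in\cL$. Define
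\[
Y=\alpha(U)P_c+\beta(U)P_d-S.
\]
Then $Y$ commutes with $U$, and $\ip{Y\ell,J\ell'}=0$ for $\ell,\ell'\in\cL$. Since $J\cL=\cL^\perp$, we get $Y\cL\subseteq\cL$. Since $Y$ commutes with $P_d$, also $Y\cL_0\subseteq\cL_0$.

Step 2: the position of $\ran P_d$. Let $\cL_\infty=\bigcap_{n\ge0}U^n\cL$ and $\cE=\cL\ominus U\cL$. We have $J\cL_\infty=\bigcap_{n\ge0}U^{-n}\cL^\perp$, so the Wold decomposition gives
\begin{equation}\label{wold}
\cK=J\cL_\infty\oplus\Bigl(\bigoplus_{n\in\mathbb Z}U^n\cE\Bigr)\oplus\cL_\infty.
\end{equation}
The space $\cL_\infty$ is invariant under $Y$ and under all bounded Borel functions of $U$. Let $\varphi=1/\beta$ on $E$ and $\varphi=0$ elsewhere. Then $\varphi(U)Y=P_d+R$, where $R=QRQ$ and, by admissibility, $\re R\le\theta Q$. Hence $\exp\bigl(s(\varphi(U)Y-I)\bigr)\to P_d$ in norm as $s\to\infty$, and so $P_d\cL_\infty\subseteq\cL_\infty$.

If $(0,0,d)\in\cL_\infty$, then multiplication by a unimodular function shows that $(0,0,\bar d)\in\cL_\infty$. The latter vector is also in $J\cL=\cL^\perp$, so $d=0$. Thus $\ran P_d$ is orthogonal to $\cL_\infty$. Being $J$-invariant, it is orthogonal to $J\cL_\infty$ as well, so it lies in the middle summand of \eqref{wold}.

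Identify that summand with $L^2(\T;\cE)$, so that $U$ is multiplication by $t$ and $\cE$ consists of the constants. Let $k$ be the function corresponding to $(0,0,1)$. For bounded $f$ the function $fk$ corresponds to $(0,0,f|_E)$. It follows that $\norm{k(t)}=1_E(t)$ almost everywhere and
\begin{equation}\label{Pd}
(P_dh)(t)=\ip{h(t),k(t)}k(t)\qquad\text{for }h\in L^2(\T;\cE).
\end{equation}

Step 3: localization at a boundary point. For $\zeta\in\D$ let $s_\zeta(t)=(1-\abs\zeta^2)^{1/2}/(1-\bar\zeta t)$, so that $\abs{s_\zeta}^2$ is the Poisson kernel. Choose a common Lebesgue point $t_0\in E$ of the bounded functions $\alpha,\beta,k$, with $\norm{k(t_0)}=1$. From now on $\zeta=rt_0$, and $o(1)$ refers to $r\uparrow1$. By Fatou's theorem,
\begin{equation}\label{fatou}
\int\bigl(\abs{\alpha-\alpha(t_0)}^2+\abs{\beta-\beta(t_0)}^2+\norm{k-k(t_0)}^2\bigr)\abs{s_\zeta}^2=o(1).
\end{equation}

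Put $\cE_\zeta=\cL\ominus(U-\zeta)\cL$ and $\cE_\zeta^0=\cL_0\ominus(U-\zeta)\cL_0$. Every isometry $W$ satisfies $W^*-\bar\zeta=W^*(I-\bar\zeta W)$, whence
\[
\cE_\zeta=s_\zeta(U)\cE,\qquad \cE_\zeta^0=s_\zeta(U)(\cL_0\ominus U\cL_0).
\]
In particular, each unit vector in either space has spectral measure $\abs{s_\zeta}^2dm$ with respect to $U$. Let $Y_\zeta$ and $Y_\zeta^0$ be the compressions of $Y/\beta(t_0)$ to $\cE_\zeta$ and $\cE_\zeta^0$. By \eqref{fatou}, they differ by $o(1)$ in norm from the corresponding compressions of
\[
P_d+R_0,\qquad\text{where } R_0=\frac{\alpha(t_0)P_c-S}{\beta(t_0)}.
\]
Here $R_0=QR_0Q$ and $\re R_0\le\theta I$. Since $P_d$ vanishes on $\cE_\zeta^0$, we obtain
\begin{equation}\label{small}
\re Y_\zeta^0\le(\theta+o(1))I.
\end{equation}

Let $\Pi_\zeta$ be the rank one projection onto the span of $s_\zeta k(t_0)\in\cE_\zeta$. By \eqref{Pd} and \eqref{fatou}, the restriction of $P_d-\Pi_\zeta$ to $\cE_\zeta$ has norm $o(1)$. Consequently, relative to $\cE_\zeta=\ran\Pi_\zeta\oplus(\cE_\zeta\ominus\ran\Pi_\zeta)$,
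\[
Y_\zeta=\left[\begin{array}{cc}1&0\\0&R_\zeta\end{array}\right]+o(1),
\]
where $R_\zeta$ is a compression of $R_0$, so that $\re R_\zeta\le\theta I$. On the circle $\abs{z-1}=(1-\theta)/3$ the resolvent of the displayed matrix has norm at most $3/(1-\theta)$. Hence, for $r$ close to $1$, the Riesz projection of $Y_\zeta$ for this circle is defined and equals $\Pi_\zeta+o(1)\ne0$. Thus $\sigma(Y_\zeta)$ contains a point with real part at least $(2+\theta)/3$.

On the other hand, by Step 1, $Y_\zeta^0$ and $Y_\zeta$ are the operators induced by $Y/\beta(t_0)$ on $\cL_0/(U-\zeta)\cL_0$ and on $\cL/(U-\zeta)\cL$. The natural map from the first quotient to the second intertwines them, and it is onto by \eqref{onto}. By the open mapping theorem, $\norm{\exp(sY_\zeta)}\le C_\zeta\norm{\exp(sY_\zeta^0)}$ for all $s\ge0$. Together with \eqref{small}, this shows that $\sigma(Y_\zeta)$ lies in the half-plane $\re z\le\theta+o(1)$. As $(2+\theta)/3>\theta$, we have a contradiction.
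\end{proof}

To any two functions $a,b\in L^2$ we associate
\begin{equation}\label{cd}
c=\frac{a+b}{\sqrt2},\qquad d=\frac{i(a-b)}{\sqrt2}.
\end{equation}
This change of variables is unitary, and $c^2+d^2=2ab$.

\begin{corollary}\label{direction}
Let $T\in\mathcal B(\cH)$ be a contraction with $\sigma(T)\subseteq\T$, let $\cM\subseteq\cH\oplus L^2$ be bi-invariant for $T\oplus Z$, and let $(\alpha,\beta,\rho)$ be an admissible triple on $E$. Then there are $(x,a)\in\cM$ and $(y,\bar b)\in\cM^\perp$ such that
\[
\rho\Bigl(\norm x^2+\norm y^2+\int_\T\abs c^2+\int_{\T\setminus E}\abs d^2\Bigr)+\re\int_E(\alpha c^2+\beta d^2)<0.
\]
\end{corollary}

\begin{proof}
With the notation of Proposition~\ref{facts}, let $W=V\oplus Z$ act on $\cK_1=(\cG_-\oplus\cH\oplus\cG_+)\oplus L^2$. The space $\cN=\cM\oplus\cG_+$ is invariant under $W$, and its orthogonal complement in $\cK_1$ is $\cN^\perp=\cM^\perp\oplus\cG_-$, where $\cM^\perp$ is taken in $\cH\oplus L^2$.

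The spectral radius of $(T\oplus Z)^{-1}$ is $1$. So, for $\zeta\in\D$, the inverse of $(T\oplus Z)-\zeta$ is a convergent power series in $(T\oplus Z)^{-1}$. Hence $(T\oplus Z)-\zeta$ maps $\cM$ onto $\cM$, and its adjoint maps $\cM^\perp$ onto $\cM^\perp$. It follows that
\begin{equation}\label{onto2}
\cN=\cG_++(W-\zeta)\cN,\qquad \cN^\perp=\cG_-+(W^*-\bar\zeta)\cN^\perp.
\end{equation}

Let $C$ be the direct sum of any conjugation on $\cG_-\oplus\cH\oplus\cG_+$ and complex conjugation on $L^2$. On $\cK=\cK_1\oplus\cK_1$ set
\[
U=W\oplus CW^*C,\qquad J(p,q)=(Cq,Cp),\qquad\cL=\cN\oplus C\cN^\perp.
\]
Then $JUJ=U^*$, $U\cL\subseteq\cL$ and $J\cL=\cL^\perp$. On the two $L^2$-coordinates $(a,b)$ of $\cK$, the operator $U$ acts as $Z\oplus Z$, and $J$ acts by $(a,b)\mapsto(\bar b,\bar a)$, that is, by $(c,d)\mapsto(\bar c,\bar d)$. Take $c|_E$ and $d|_E$ as the last two coordinates of $\cK$, and collect all the others in $\cK_0$. We are now in the setting of Proposition~\ref{key}; condition \eqref{onto} follows from \eqref{onto2}, because $\cG_+\oplus C\cG_-\subseteq\cL_0$.

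Multiply the vector given by that proposition by a unimodular scalar so that $\int_E(\alpha c^2+\beta d^2)$ becomes negative. This vector has the form $\bigl((x+g_+,a),C(y+g_-,\bar b)\bigr)$ with $(x,a)\in\cM$, $(y,\bar b)\in\cM^\perp$ and $g_\pm\in\cG_\pm$. Discarding $\norm{g_\pm}^2$ from the inequality gives the result.
\end{proof}

We can now prove the criterion announced in the introduction.

\begin{theorem}\label{maintheorem}
Let $T\in\mathcal B(\cH)$ be a contraction with $\sigma(T)\subseteq\T$. Then $T$ has a non-trivial bi-invariant subspace if and only if there are non-zero $x,y\in\cH$ and a complex Borel measure $\nu$ on $\T$ such that
\[
\ip{T^nx,y}=\int t^n\,d\nu\qquad\text{for all }n\in\mathbb Z.
\]
\end{theorem}

\begin{proof}
A non-trivial bi-invariant subspace exists exactly when the condition holds with $\nu=0$. We therefore start from a solution with $\nu\ne0$ and produce one with $\nu=0$. If the unitary part of $T$ is non-zero, then $T$ has a non-trivial reducing subspace, so we assume that $T$ is completely non-unitary. Then there is $h\in L^1$ such that $\nu-h\,dm$ annihilates $t^n$ for all $n\ge0$, and $\nu$ is absolutely continuous by the F.~and M.~Riesz theorem.

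Let $\cZ$ be the closed subset of $\cH\times\cH\times L^1$ consisting of the triples $(x,y,\mu)$ with
\[
\ip{T^nx,y}+\int t^n\mu=0\qquad\text{for all }n\in\mathbb Z.
\]
In such a triple $\mu$ is determined by $x$ and $y$. Put $j(x,y)=\int(2\abs\mu+\abs\mu^{1/2})$ if $(x,y,\mu)\in\cZ$, and $j(x,y)=\infty$ if there is no such $\mu$.

Step 1: an extremal problem. We are given $(x,y,\mu)\in\cZ$ with $\mu\ne0$. Choose continuous functions $\varphi_1,\varphi_2$ on $\T$ with disjoint supports and $\int\varphi_i\mu\ne0$. Choose trigonometric polynomials $p_n\to\varphi_1$ and $q_n\to\varphi_2$ uniformly. The triples $(p_n(T)x,q_n(T)^*y,p_nq_n\mu)$ belong to $\cZ$, and their last entries tend to $0$ in $L^1$. The norms of the first two entries stay away from $0$ for large $n$, because $\ip{p_n(T)x,y}$ and $\ip{x,q_n(T)^*y}$ have non-zero limits. Normalizing, we find unit vectors $x_0,y_0$ with $j(x_0,y_0)<1/8$.

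Apply Theorem~\ref{stegall} to the lower semicontinuous envelope of the function $\norm{x-x_0}^2+\norm{y-y_0}^2+j(x,y)$ on $\cH\oplus\cH$. Up to a constant, adding a linear functional amounts to moving $x_0$ and $y_0$. Also, a minimizing sequence for a function is minimizing for its envelope. Hence there are $x_1,y_1$ within distance $1/4$ of $x_0,y_0$, and vectors $x_*,y_*$, with the following property:
\begin{equation}\label{strong}
(x_n,y_n)\to(x_*,y_*)\quad\text{whenever}\quad F(x_n,y_n,\mu_n)\to\inf\nolimits_\cZ F,
\end{equation}
where $F$ is defined on $\cZ$ by
\[
F(x,y,\mu)=\norm{x-x_1}^2+\norm{y-y_1}^2+\int\bigl(2\abs\mu+\abs\mu^{1/2}\bigr).
\]
Testing with $x_0,y_0$ gives $\inf F<1/4$. So $x_*,y_*$ are within distance $1/2$ of $x_1,y_1$, and both are non-zero. Our goal is to show that $(x_*,y_*,0)\in\cZ$.

Step 2: regularization. For $0<\varepsilon<1$ and $z\in\mathbb C$ put
\[
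\abs z_\varepsilon=(\abs z^2+\varepsilon^2)^{1/2},\qquad\chi(z)=z\abs z_\varepsilon^{-1/2}.
\]
The map $\chi$ is a homeomorphism of $\mathbb C$, and $\abs{\chi(z)}^2\le\abs z\le\varepsilon+2\abs{\chi(z)}^2$. By Vitali's theorem, if $\chi(\mu_n)\to w$ in $L^2$, then $\mu_n\to\chi^{-1}(w)$ in $L^1$. Therefore $(x,y,\mu)\mapsto(x,y,\chi(\mu))$ identifies $\cZ$ with a closed subset of $\cH\oplus\cH\oplus L^2$. On this subset the functional obtained from $F$ by replacing $\abs\mu$ with $\abs\mu_\varepsilon$ is continuous and grows quadratically. Extend it by $+\infty$ and apply Theorem~\ref{stegall}. We obtain $(p,q,g)\in\cH\oplus\cH\oplus L^2$ of norm at most $\varepsilon$ such that
\[
F_\varepsilon(x,y,\mu)=\norm{x-x_1}^2+\norm{y-y_1}^2+\re\bigl(\ip{x,p}+\ip{y,q}\bigr)+\int\psi_t(\mu(t)),
\]
where
\[
\psi_t(z)=2\abs z_\varepsilon+\abs z_\varepsilon^{1/2}+\re\bigl(\chi(z)\overline{g(t)}\bigr),
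\]
attains its minimum on $\cZ$ at some point $(x_\varepsilon,y_\varepsilon,\mu_\varepsilon)$. On $\cZ$ we have $\abs{F_\varepsilon-F}\le C\sqrt\varepsilon\,(1+F)$ with $C$ independent of $\varepsilon$. Thus $F(x_\varepsilon,y_\varepsilon,\mu_\varepsilon)\to\inf F$, and \eqref{strong} gives
\begin{equation}\label{conv}
x_\varepsilon\to x_*,\qquad y_\varepsilon\to y_*,\qquad\norm{\mu_\varepsilon}_1=O(1)\qquad\text{as }\varepsilon\to0.
\end{equation}

Step 3: the second variation. Fix $\varepsilon$, write $\mu=\mu_\varepsilon$, and let $\omega\in L^2$ be a measurable square root of $\mu$. Let $\cM$ be the closed span of the vectors $(T^nx_\varepsilon,t^n\omega)$, $n\in\mathbb Z$. This space is bi-invariant for $T\oplus Z$, and $(y_\varepsilon,\bar\omega)\in\cM^\perp$. Consequently, for $(x,a)\in\cM$, $(y,\bar b)\in\cM^\perp$ and real $s$, the triple $(x_\varepsilon+sx,y_\varepsilon+sy,\mu^{(s)})$ belongs to $\cZ$, where, in the notation \eqref{cd},
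\[
\mu^{(s)}=(\omega+sa)(\omega+sb)=\mu+\sqrt2\,s\omega c+\tfrac12s^2(c^2+d^2).
\]
By Taylor's formula, the functions
\[
\Delta_s(t)=\frac{\psi_t(\mu^{(s)}(t))+\psi_t(\mu^{(-s)}(t))-2\psi_t(\mu(t))}{2s^2}
\]
converge pointwise as $s\to0$ to $\gamma\abs c^2+\re(\alpha c^2+\beta d^2)$, where
\begin{equation}\label{coeff}
\beta=\partial\psi_t,\qquad\alpha=\partial\psi_t+2z\,\partial^2\psi_t,\qquad\gamma=2\abs z\,\partial\bar\partial\psi_t .
\end{equation}
Here $\partial=\partial/\partial z$, and everything is evaluated at $z=\mu(t)$.

We need a majorant for $\Delta_s$. The functions $\abs z_\varepsilon$, $\abs z_\varepsilon^{1/2}$ and $\chi(z)$ are smooth in $(z,\varepsilon)\ne0$ and homogeneous of degrees $1$, $1/2$ and $1/2$. Hence the real derivatives of $\psi_t$ satisfy
\[
\norm{D\psi_t(z)}\le K(t),\qquad\norm{D^2\psi_t(z)}\le K(t)/\abs z_\varepsilon,
\]
where $K=C_\varepsilon(1+\abs g)$ for a constant $C_\varepsilon\ge1$. Using the second bound when $\abs w\le\abs z_\varepsilon/2$ and the first one otherwise, we get
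\[
\abs{\psi_t(z+w)-\psi_t(z)-D\psi_t(z)w}\le4K(t)\abs w^2/\abs z_\varepsilon.
\]
Apply this with $z=\mu$ and $w=\pm\sqrt2\,s\omega c$, and use the first bound for the remaining term of $\mu^{(\pm s)}$. The result is
\begin{equation}\label{dominate}
\abs{\Delta_s}\le9K\bigl(\abs c^2+\abs d^2\bigr).
\end{equation}
Whenever the right-hand side is integrable, minimality and dominated convergence yield
\begin{equation}\label{second}
\norm x^2+\norm y^2+\int\Bigl(\gamma\abs c^2+\re(\alpha c^2+\beta d^2)\Bigr)\ge0.
\end{equation}

Step 4: $\mu_\varepsilon\to0$ in measure. We claim that for small $\varepsilon$ the set
\[
E_0=\{t:\abs{\mu(t)}\ge\sqrt\varepsilon,\ \abs{g(t)}\le\sqrt\varepsilon\}
\]
is null. For the function $\abs z^\kappa$, the three expressions in \eqref{coeff} equal, respectively,
\[
\frac\kappa2\,\frac{\abs z^\kappa}{z},\qquad\frac{\kappa(\kappa-1)}2\,\frac{\abs z^\kappa}{z},\qquad\frac{\kappa^2}2\abs z^{\kappa-1}.
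\]
For $t\in E_0$ and $z=\mu(t)$, the derivatives of order $i=1,2$ of $\psi_t(z)-2\abs z-\abs z^{1/2}$ are
\[
O\bigl(\varepsilon^2\abs z^{-1-i}+\varepsilon^2\abs z^{-3/2-i}+\abs{g(t)}\abs z^{1/2-i}\bigr)=O\bigl(\sqrt\varepsilon\,\abs z^{1/2-i}\bigr),
\]
with absolute constants. Writing $\tau=\abs\mu^{-1/2}$ and $u=\abs\mu/\mu$, we therefore have on $E_0$
\begin{align*}
\beta&=u\bigl(1+\tau/4+O(\sqrt\varepsilon\,\tau)\bigr),\\
\alpha&=u\bigl(-\tau/8+O(\sqrt\varepsilon\,\tau)\bigr),\\
\gamma&=1+\tau/8+O(\sqrt\varepsilon\,\tau).
\end{align*}
So, if $\varepsilon$ is below an absolute constant, then $\abs\beta>\max(\gamma,1)$ and $\re(\alpha/\beta)<0$ on $E_0$.

Suppose that $m(E_0)>0$. Then there are rational numbers $1\le\rho<\rho'$ and a Borel set $E\subseteq E_0$ of positive measure on which $\gamma\le\rho$ and $\abs\beta\ge\rho'$. The functions $\alpha$, $\beta$ and $K$ are bounded on $E$. Since $\log K\in L^1$, there is an outer function $f$ with $\abs f=1$ on $E$ and $\abs f^2=1/(9K)$ off $E$. In particular $\norm{f(T)}\le1$. The operator $f(T)\oplus f(Z)$ is a weak limit of polynomials in $T\oplus Z$, so it leaves $\cM$ invariant.

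Given $(x,a)\in\cM$ and $(y,\bar b)\in\cM^\perp$, apply Step 3 to $(f(T)x,fa)\in\cM$ and $(f(T)^*y,\overline{fb})\in\cM^\perp$. This replaces $c,d$ with $fc,fd$. The majorant in \eqref{dominate} becomes $9K\abs f^2(\abs c^2+\abs d^2)$, which is integrable and equals $\abs c^2+\abs d^2$ off $E$. Hence \eqref{second} gives
\[
\norm x^2+\norm y^2+\int_{\T\setminus E}(\abs c^2+\abs d^2)+\rho\int_E\abs c^2+\re\int_Ef^2(\alpha c^2+\beta d^2)\ge0.
\]
Since $\rho\ge1$, this contradicts Corollary~\ref{direction} for the admissible triple $(f^2\alpha,f^2\beta,\rho)$, and the claim is proved. It follows that
\[
m\{\abs{\mu_\varepsilon}\ge\sqrt\varepsilon\}\le m\{\abs g>\sqrt\varepsilon\}\le\varepsilon.
\]

Step 5: passage to the limit. We finish with the usual argument for the Khinchin--Ostrowski theorem. Fix $\delta>0$, and let $f_\varepsilon$ be the outer function with $\abs{f_\varepsilon}=\min(1,\delta/\abs{\mu_\varepsilon})$ and $f_\varepsilon(0)>0$. From $\log s\le\sqrt s$, the Cauchy--Schwarz inequality, Step 4 and \eqref{conv}, we get
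\[
-\log f_\varepsilon(0)=\int\log^+\frac{\abs{\mu_\varepsilon}}\delta\le\Bigl(m\{\abs{\mu_\varepsilon}>\delta\}\,\frac{\norm{\mu_\varepsilon}_1}\delta\Bigr)^{1/2}\longrightarrow0.
\]
As $\abs{f_\varepsilon}\le1$, it follows that $f_\varepsilon\to1$ in $L^2$, so the contractions $f_\varepsilon(T)$ tend weakly to $I$. By weak$^*$ continuity, the equations defining $\cZ$ give $\ip{f_\varepsilon(T)T^nx_\varepsilon,y_\varepsilon}=-\int f_\varepsilon t^n\mu_\varepsilon$ for $n\in\mathbb Z$. Using the norm convergence in \eqref{conv}, we conclude that
\[
\abs{\ip{T^nx_*,y_*}}=\lim_{\varepsilon\to0}\Bigl|\int f_\varepsilon t^n\mu_\varepsilon\Bigr|\le\delta.
\]
Since $\delta$ is arbitrary, the non-zero bi-invariant subspace generated by $x_*$ is orthogonal to $y_*\ne0$.
\end{proof}

\section{Invariant half-spaces}

For compact perturbations of unitary operators, the measure required in Theorem~\ref{maintheorem} is provided by the following result from~\cite{Lo91}, in which $\norm{\cdot}_e$ is the essential norm.

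\begin{theorem}[Lomonosov]\label{lomonosov}
Let $\mathcal A$ be a proper weakly closed subalgebra of $\mathcal B(\cH)$. Then there are unit vectors $x,y$ such that $\abs{\ip{Ax,y}}\le\norm A_e$ for all $A\in\mathcal A$.
\end{theorem}

\begin{proposition}\label{circle}
Let $T\in\mathcal B(\cH)$ be a contraction such that $\sigma(T)\subseteq\T$ and $I-T^*T$ is compact. Then $T$ has a non-trivial bi-invariant subspace.
\end{proposition}

\begin{proof}
The image of $T$ in the Calkin algebra is an invertible isometry, hence unitary. The weakly closed algebra generated by $T$ and $T^{-1}$ is commutative, hence proper. By Theorem~\ref{lomonosov} there are unit vectors $x,y$ with
\[
\abs{\ip{p(T)x,y}}\le\norm{p(T)}_e\le\max_\T\abs p
\]
for all trigonometric polynomials $p$. The functional $p\mapsto\ip{p(T)x,y}$ is therefore given by a measure on $\T$, and Theorem~\ref{maintheorem} applies.
\end{proof}

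Removing the assumption on the spectrum, and obtaining a half-space, is now a matter of dealing with eigenvectors, much as in~\cite{PT}.

\begin{theorem}\label{halfspace}
Every contraction $T\in\mathcal B(\cH)$ such that $I-T^*T$ is compact has an invariant half-space.
\end{theorem}

\begin{proof}
The image of $T$ in the Calkin algebra is an isometry, so $T-\lambda$ is semi-Fredholm for all $\lambda\in\D$. By the punctured neighbourhood theorem \cite[Section IV.5]{Ka}, the dimensions of $\ker(T-\lambda)$ and $\ker(T-\lambda)^*$ are constant outside a subset of $\D$ with no accumulation point in $\D$.

Case 1: one of the two constants is non-zero. Then $R=T$ or $R=T^*$ has all but countably many points of $\D$ as eigenvalues. The corresponding eigenvectors belong to the completely non-unitary part $R_0$ of $R$. Choose an infinite Blaschke product $b$ whose zeros are distinct eigenvalues, and let $\cM$ be the closed span of the eigenvectors for these zeros. Then $\cM$ is infinite dimensional, $R$-invariant and contained in $\ker b(R_0)$. Since $b(R_0)$ is injective on the linear span of the eigenvectors for the other eigenvalues in $\D$, the codimension of $\cM$ is infinite. So $\cM$ or $\cM^\perp$ is an invariant half-space for $T$.

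Case 2: both constants are zero. Then $\sigma(T)\cap\D$ consists of isolated eigenvalues with Riesz projections of finite rank. Suppose there are infinitely many of them, say $\lambda_1,\lambda_2,\dots$. The closed span of the eigenvectors for all $\lambda_{2n}$ is annihilated by the Riesz projection of each $\lambda_{2n+1}$, so it is an invariant half-space. If there are only finitely many, we may restrict $T$ to a spectral subspace of finite codimension. This preserves the hypotheses and allows us to assume that $\sigma(T)\subseteq\T$.

Since $T$ is a contraction, $T$ and $T^*$ now have the same eigenvectors. Their closed span reduces $T$ to a diagonal operator, and if it is infinite dimensional we are done. Otherwise we pass to its orthogonal complement, on which neither $T$ nor $T^*$ has an eigenvector. The invariant subspace given by Proposition~\ref{circle} can then have neither finite dimension nor finite codimension.
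\end{proof}

Recall that an operator is \term{triangularizable} if some maximal chain of subspaces of $\cH$ consists of invariant subspaces for it.

\begin{theorem}\label{dissipative}
Let $A\in\mathcal B(\cH)$ be such that $\im A$ is positive and compact. Then $A$ has an invariant half-space, and $A$ is triangularizable.
\end{theorem}

\begin{proof}
Fix $s>2\norm A$ and let $T=(A-is)(A+is)^{-1}$. The operator
\[
I-T^*T=4s\,(A^*-is)^{-1}(\im A)(A+is)^{-1}
\]
is positive and compact, so $T$ has an invariant half-space by Theorem~\ref{halfspace}. We have $\norm{I+T}=2\norm{A(A+is)^{-1}}<2$. Hence
\[
A=is(I+T)\bigl(2I-(I+T)\bigr)^{-1}
\]
is a norm limit of polynomials in $T$, and the half-space is invariant under $A$.

Now take a maximal chain of invariant subspaces of $A$. It contains $\{0\}$ and $\cH$, and is closed under intersections and closed spans. If $\cM\subset\cN$ are consecutive members, the compression of $A$ to $\cN\ominus\cM$ has positive compact imaginary part and, by maximality, no non-trivial invariant subspace. By the first part $\cN\ominus\cM$ is finite dimensional, hence one dimensional. The chain is therefore maximal among all chains of subspaces.
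\end{proof}

Applying the theorem to $\pm(A+zK)$, we obtain its formulation in terms of perturbations.

\begin{corollary}
If $A\in\mathcal B(\cH)$ is self-adjoint and $K$ is positive and compact, then $A+zK$ has an invariant half-space for every $z\in\mathbb C$.
\end{corollary}

\begin{remark}
Compactness cannot be omitted from Theorems~\ref{halfspace} and~\ref{dissipative}. The operator without invariant subspaces from~\cite{Cl} becomes a contraction after scaling, and its imaginary part becomes positive after adding a multiple of $iI$. We do not know whether positivity can be omitted from Theorem~\ref{dissipative}. Our proof uses it through the unitary dilation in Corollary~\ref{direction} and the $H^\infty$ calculus in Theorem~\ref{maintheorem}.
\end{remark}

\end{document}
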